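\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[a4paper,width=16.5cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\oP}{\mathcal{P}}
\newcommand{\dd}{{\rm d}}
\newcommand{\Area}{{\rm Area}}
\newcommand{\Length}{{\rm Length}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\mass}{{\rm mass}}

\title{Rational curves generating all Ahlfors currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

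\begin{document}

\begin{abstract}
We determine the Ahlfors currents of every projective manifold $X\subset\CP^N$. They are exactly those weak limits of normalized rational curves of $\CP^N$ which are supported in $X$. Every Nevanlinna current is of this form, and on $\CP^N$ itself the three classes coincide. The proof closes up a holomorphic disc with negligible boundary to rational curves, at a cost in degree which is negligible compared with its area. It follows that the Kobayashi hyperbolicity of $X$ can be read off from the rational curves of the ambient space, and that one entire curve of arbitrarily slow transcendental growth generates all Nevanlinna/Ahlfors currents of $\CP^N$. On an arbitrary complex torus, where Wu and Xie had found the cohomology classes of these currents, we find the currents themselves: they are exactly the averages of the currents of affine lines.
\end{abstract}

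\maketitle

\section{\bf Introduction}

The conjectures of complex hyperbolicity, starting with that of Green and Griffiths~\cite{GG}, predict that entire curves in a projective manifold are governed by algebraic geometry. An entire curve has no degree and no homology class, so one replaces it by a closed positive current. McQuillan~\cite{McQ} used {\em Nevanlinna currents} for this purpose in his work on surfaces of general type. Duval~\cite{Du08} proved that a compact complex manifold is Kobayashi hyperbolic if and only if it carries no {\em Ahlfors current}.

We use the definitions of~\cite{WX}. Let $(X,\omega)$ be a connected compact Hermitian manifold, and let $f_j:\overline\D\to X$ be nonconstant holomorphic discs, smooth up to the boundary. A weak limit of the currents $(f_j)_*[\D]/\Area f_j(\D)$ is an Ahlfors current if
\[
\Length f_j(\partial\D)=o\big(\Area f_j(\D)\big).
\]
A weak limit of the currents $\int_0^1(f_j)_*[\D_t]\,\frac{\dd t}{t}$, normalized to have mass $1$, is a Nevanlinna current if
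\[
\int_0^1\Length f_j(\partial\D_t)\,\frac{\dd t}{t}=o\Big(\int_0^1\Area f_j(\D_t)\,\frac{\dd t}{t}\Big).
\]
Areas and lengths are counted with multiplicity. The main examples come from the concentric discs of an entire curve. Changing $\omega$ only multiplies each such current by a constant, so we may choose $\omega$ as we please.

\smallskip

Several recent works show how varied these currents are. Huynh and Xie~\cite{HX} constructed an entire curve with cohomologically different Ahlfors currents. Sibony then asked whether, in projective spaces and in tori, a single entire curve can generate all of them. This was confirmed by Xie~\cite{Xie} with discs of varying centers, and by Chen, Forn\ae ss and Xie~\cite{CFX} with concentric discs. Wu and Xie~\cite{WX} realized all possible cohomology classes on a torus, and all shapes of Siu's decomposition on $\CP^1\times E$. In the opposite direction, an irreducible curve charged by an Ahlfors current has geometric genus at most $1$~\cite{Du06}. Dinh, Nguyen and Vu~\cite{DNV} work instead with a larger and softer class, that of liftable currents. These results leave the underlying question open, even for $\CP^2$.

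\begin{question}\label{question}\rm
Which closed positive currents are Nevanlinna/Ahlfors currents?
\end{question}

On a projective manifold, the answer is given by algebraic curves of genus zero.

\begin{mainthm}\label{thmA}
Let $X$ be a connected complex submanifold of $Y=\CP^N$, with the Fubini--Study form. A current on $X$ is an Ahlfors current if and only if it is the weak limit in $Y$ of a sequence $[R_j]/\deg R_j$, where the $R_j\subset Y$ are irreducible rational curves.

Every Nevanlinna current on $X$ is an Ahlfors current, and the converse holds when $X=Y$. All of this remains true if $Y$ is any flag manifold $G/P$.
\end{mainthm}

The curves $R_j$ cannot in general be taken inside $X$, as abelian varieties show. We make no claim about the converse implication, from Ahlfors to Nevanlinna, for a general $X$.

Approximation of discs by rational curves is classical in $\CP^N$, and is now available in all rationally connected manifolds~\cite{DGX}. Such statements compare a disc with a part of a rational curve, and the remaining part may carry almost all of the area. Theorem~\ref{thmA} needs that remaining part to be negligible. In this sense it is a closing lemma. Here are two consequences.

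\begin{corollary}\label{cor-hyp}
\begin{enumerate}
\item A projective manifold $X\subset\CP^N$ is Kobayashi hyperbolic if and only if there is $\epsilon>0$ such that every rational curve $R\subset\CP^N$ has area at least $\epsilon\deg R$ outside the $\epsilon$-neighborhood of $X$.
\item For an irreducible curve $C\subset\CP^N$, the current $[C]/\deg C$ is a limit of normalized rational curves if and only if $C$ has geometric genus $0$ or $1$.
\end{enumerate}
\end{corollary}

In both statements one implication follows from Duval's theorems. What is new is that an entire curve always forces rational curves to concentrate. We also obtain a sharp form of the answer to Sibony's question. Write $T_f(r)=\int_1^r\Area f(\D_t)\,\dd t/t$, and recall that $T_f(r)=O(\log r)$ only for rational $f$.

\begin{corollary}\label{cor-slow}
Let $Y$ be $\CP^N$ or a flag manifold, and let $\chi(r)$ be any function tending to $+\infty$. There is an entire curve $f:\C\to Y$, with $T_f(r)\leqslant\chi(r)\log r$ for large $r$, whose concentric discs generate all Nevanlinna and all Ahlfors currents of $Y$.
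\end{corollary}

\smallskip

We turn to a complex torus $\T=\C^n/\Lambda$, algebraic or not, with the Euclidean form. For a unit vector $v\in\C^n$, let $K_v$ be the closure of the image of $\C v$ in $\T$. It is a real subtorus, with Haar probability measure $\dd x$. The affine line through $a\in\T$ in the direction $v$ has the current
\[
\langle T_{v,a},\theta\rangle:=\int_{K_v}\theta_{a+x}(v,iv)\,\dd x .
\]
Wu and Xie~\cite{WX} showed that every Nevanlinna/Ahlfors current is {\em cohomologous} to a convex combination of such currents. In fact no other currents occur.

\begin{mainthm}\label{thmB}
For a current $T$ on a complex torus, the following are equivalent:
\begin{enumerate}
\item $T$ is an Ahlfors current;
\item $T$ is a Nevanlinna current;
\item $T=\int T_{v,a}\,\dd\nu(v,a)$ for some probability measure $\nu$.
\end{enumerate}
\end{mainthm}

So the flexibility found in~\cite{WX} comes with a strong rigidity. For instance, on a torus containing no elliptic curve, every Nevanlinna/Ahlfors current has zero Lelong number at every point, because each $T_{v,a}$ does.

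\smallskip

The proofs rest on convexity. We allow planar surfaces with arbitrarily many holes in place of discs, so that pieces can be removed without leaving the class. An extreme current is then determined by any definite proportion of the surface. The theorem of Grigor'yan, Netrusov and Yau~\cite{GNY}, which refines a construction of Korevaar~\cite{Kor}, provides such a proportion in the form of round discs and annuli of area about $M$. Each of them is closed up at a cost of $O(\sqrt M\log M)$ in degree.

The appearance of both discs and annuli, and the use of genus in Lemma~\ref{lem-limit}, are inspired by Duval~\cite{Du06,Du08}. Correcting a map by adding many small spheres is the principle behind the Runge theorems of Donaldson~\cite{Don} and Gournay~\cite{Gou}; here we have to count the spheres. Section~\ref{sect-tori} also uses Ahlfors' theory of islands~\cite{Ahl,Du14} and a construction from~\cite{WX}.

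\medskip
\noindent\textbf{Notation:} We write $\lesssim$ for inequalities up to a constant which depends only on the target manifold. A {\em rational cycle} is a finite sum, possibly empty, of currents of integration on rational curves. For a current $S$ we put $\mass(S)=\langle S,\omega\rangle$ and $\|S\|=\sup|\langle S,\theta\rangle|$, the supremum being over the $2$-forms of $\mathcal C^1$-norm at most $1$. This norm metrizes weak convergence of positive currents of bounded mass. The {\em width} of an annulus $\{r<|z|<R\}$ means $\log(R/r)$.

\section{\bf Planar surfaces producing all Ahlfors currents}\label{sect-planar}

In this section $(Y,\omega)$ is any connected compact K\"ahler manifold. We often use the length-area inequality, which follows from Cauchy--Schwarz. If $f$ is holomorphic on a part of an annulus of width $\delta$ and has area at most $a$ there, then
\begin{equation}\label{length-area}
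\text{a set of concentric circles of positive measure have $f$-length }\lesssim\sqrt{a/\delta}.
\end{equation}

\subsection{A convex set of currents}

A {\em planar curve} in $Y$ is a holomorphic map $f$ to $Y$, defined near a compact set $\Sigma\subset\C$ which is a finite disjoint union of domains with piecewise smooth boundary. Let $\oP(Y)$ be the set of weak limits of currents $(f_j)_*[\Sigma_j]/\Area f_j(\Sigma_j)$ of planar curves such that
\[
\Length f_j(\partial\Sigma_j)=o\big(\Area f_j(\Sigma_j)\big).
\]
We say that such a sequence {\em generates} its limit. There is no condition on the number of boundary components.

\begin{lemma}\label{lem-convex}
\begin{enumerate}
\item The set $\oP(Y)$ is compact and convex, and it contains all Nevanlinna and Ahlfors currents.
\item Let $S_j=\sum_i\lambda_{ij}(f_{ij})_*[\D]$ be finite positive combinations of holomorphic discs with $\sum_i\lambda_{ij}\Length f_{ij}(\partial\D)=o(\mass(S_j))$. Then every limit of $S_j/\mass(S_j)$ is an Ahlfors current. In particular, the Ahlfors currents form a compact convex set.
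\end{enumerate}
\end{lemma}

\begin{proof}
A diagonal argument shows that $\oP(Y)$, the set of Ahlfors currents and the set of Nevanlinna currents are closed. In a finite positive combination of planar curves, we can make the coefficients rational, clear denominators, and take a disjoint union of copies. This gives convexity. Replacing the integral $\int_0^1\dd t/t$ by Riemann sums gives the assertion on Nevanlinna currents.

For (2) we use the dumbbells of~\cite{CFX}. Fix $j$. We may assume that all $\lambda_{ij}=1$ and that the discs are holomorphic near $\overline\D$. Precompose them with $z^k$, place their domains in a row in $\C$, and join consecutive ones by segments. Extend the map over each segment by a $\mathcal C^1$ path of length at most ${\rm diam}\,Y+1$. By Mergelyan's theorem for manifold-valued maps on admissible sets~\cite{FFW}, the result is a $\mathcal C^1$ limit of maps holomorphic on neighborhoods of this set. Restricting one of them to a thin simply connected neighborhood, we get a disc whose current is as close to $kS_j$ as we like. Its boundary length is at most $k\sum_i\Length f_{ij}(\partial\D)$ plus a constant independent of $k$. Now let $k\to\infty$.
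\end{proof}

\begin{lemma}\label{lem-cut}
Let $T$ be an extreme point of $\oP(Y)$, generated by $(\Sigma_j,f_j)$ of area $\mathsf A_j$. Cut $\Sigma_j$ into two planar curves $\Sigma_j',\Sigma_j''$ along arcs of total $f_j$-length $o(\mathsf A_j)$. If $\Area f_j(\Sigma_j')\geqslant c\,\mathsf A_j$ for some $c>0$, then $(\Sigma_j',f_j)$ generates $T$ as well.
\end{lemma}

\begin{proof}
Along a subsequence, $(\Sigma'_j,f_j)$ generates some $T'$, and its share of the area tends to some $\lambda\geqslant c$. If $\lambda=1$ then $T'=T$. Otherwise $T=\lambda T'+(1-\lambda)T''$ with $T''\in\oP(Y)$, and again $T'=T$.
\end{proof}

Let $M$ be large. An {\em $M$-ring} is a holomorphic map $u$ to $Y$, defined near a round annulus or disc $A=\{r\leqslant|z|\leqslant R\}$, $r\geqslant0$, with the following properties. Its area is at most $M$. The one or two boundary circles have disjoint collars in $A$ of width $M^{-1/2}$, and the area of $u$ on each collar is at most $M^{1/2}$.

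\begin{proposition}\label{prop-rings}
Let $T$ be an extreme point of $\oP(Y)$ supported in a closed set $K$. Then $T=\lim S_j/\mass(S_j)$, where
\[
S_j=Z_j+\sum_{i=1}^{k_j}(u_{ij})_*[A_{ij}],\qquad k_jM_j=O(\mass(S_j)),\qquad M_j\to\infty,
\]
the $Z_j$ are rational cycles in $K$, and the $u_{ij}$ are $M_j$-rings with values in $K$.
\end{proposition}

We first draw a consequence.

\begin{proposition}\label{prop-sub}
Let $X\subset Y$ be a connected compact complex submanifold, possibly equal to $Y$. The Ahlfors currents of $X$ are exactly the elements of $\oP(Y)$ supported in $X$.
\end{proposition}

\begin{proof}
These elements form a closed face of $\oP(Y)$, which contains the Ahlfors currents of $X$. By the Krein--Milman theorem and Lemma~\ref{lem-convex}(2), it suffices to show that an extreme point $T$ of the face is an Ahlfors current of $X$. Apply Proposition~\ref{prop-rings} with $K=X$.

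By~\eqref{length-area}, we may shrink each ring inside its collars so that its boundary has length $\lesssim\sqrt{M_j}$. This removes an area $\lesssim\sqrt{M_j}$. If the ring is an annulus, compose it with the exponential on a rectangle which covers it $p$ times. For large $p$ this is a disc of boundary length $\lesssim p\sqrt{M_j}$, whose current is $p$ times that of the ring. Finally, a rational curve is a limit of discs whose boundary lengths tend to $0$. Since $k_j\sqrt{M_j}=o(\mass(S_j))$, Lemma~\ref{lem-convex}(2) applies in $X$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-rings}}

We need a compactness statement which involves no parametrization.

\begin{lemma}\label{lem-limit}
Let $(V,\Omega)$ be a K\"ahler manifold. Let $\Sigma_j\subset\C$ be surfaces with smooth boundary, not necessarily compact, and let $F_j:\Sigma_j\to V$ be proper, locally Lipschitz maps of bounded area. Assume that
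\[
\Length F_j(\partial\Sigma_j)\to0,\qquad\int_{\Sigma_j}|\bar\partial F_j|^2\to0 .
\]
Then a subsequence of $(F_j)_*[\Sigma_j]$ converges to a positive holomorphic $1$-cycle, all of whose compact irreducible components are rational.
\end{lemma}

\begin{proof}
By the Federer--Fleming compactness theorem~\cite[4.2.17]{Fed}, a subsequence converges to a closed locally integral current $\Gamma$. The area element of $F_j$ is at most $F_j^*\Omega+O(|\bar\partial F_j|^2)$. Together with Wirtinger's inequality, this shows that the images of the area measures converge to $\Gamma\wedge\Omega$, and that this is the mass measure of $\Gamma$. So $\Gamma$ is positive of bidimension $(1,1)$. By King's theorem~\cite{King}, a closed positive locally rectifiable current is a positive holomorphic cycle.

Suppose that a compact component $C$, of multiplicity $m$, has positive geometric genus. Choose two loops on $C$ which cross once transversally, and a connected neighborhood $C_0\subset C$ of their union whose closure consists of smooth points of ${\rm supp}\,\Gamma$. Let $s$ and $t$ be transverse coordinates on thin closed annuli around the two loops. Take closed forms $\alpha=a(s)\,\dd s$ and $\beta=b(t)\,\dd t$ supported in these annuli, with $\int\alpha\wedge\beta=1$.

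Choose a closed tube over $\overline{C_0}$, with projection $p$ and radial function $\rho\leqslant1$, which meets ${\rm supp}\,\Gamma$ only in $\overline{C_0}$. The area of $F_j$ in $\{1/2\leqslant\rho\leqslant1\}$ tends to $0$. By the coarea formula, there are $\rho_j\in(1/2,1)$ such that the slice of $F_j$ by $\{\rho=\rho_j\}$ has length tending to $0$. Put
\[
U_j:=F_j^{-1}\big(p^{-1}(C_0)\cap\{\rho<\rho_j\}\big)\setminus\partial\Sigma_j .
\]
Then $p\circ F_j:U_j\to C_0$ is proper outside a closed set $E_j\subset C_0$ whose length tends to $0$. Its degree is a function $d_j$ on $C_0$ which converges weakly to $m$, and whose total variation tends to $0$. Hence $d_j\to m$ in $L^1_{\rm loc}$.

The compact sets of values taken by $s$ and $t$ on $E_j$ have measure tending to $0$. So there are uniformly bounded smooth forms $\alpha_j=a_j(s)\,\dd s$ and $\beta_j=b_j(t)\,\dd t$, supported in the same annuli, which vanish near $E_j$ and converge in measure to $\alpha$ and $\beta$. Their pull-backs are closed forms with compact support in $U_j\subset\C$. They are therefore exact on $\C$, and
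\[
0=\int_{U_j}(p\circ F_j)^*(\alpha_j\wedge\beta_j)=\int_{C_0}d_j\,\alpha_j\wedge\beta_j\longrightarrow m .
\]
This is a contradiction.
\end{proof}

For $A=\{r\leqslant|z-z_0|<R\}$ with $r\geqslant0$, write $2A=\{r/2\leqslant|z-z_0|<2R\}$. We use the following case of~\cite[Theorem~1.1]{GNY}.

\smallskip\noindent
{\bf Theorem of Grigor'yan--Netrusov--Yau.} {\it There is an absolute constant $c>0$ with the following property. For every finite non-atomic measure $\mu$ on $\C$ and every $k\geqslant1$, there are annuli $A_1,\dots,A_k$ with $\mu(A_i)\geqslant c\,\mu(\C)/k$ such that the $2A_i$ are pairwise disjoint.}

\smallskip

Let $(\Sigma,f)$ be a member of a sequence generating $T$, with area $\mathsf A$ and boundary length $\mathsf L$. We suppress the index. Taking disjoint copies, we may assume that $\mathsf A\to\infty$. After a small change of $\Sigma$, we may assume that $\partial\Sigma$ is real analytic.

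\medskip\noindent
{\bf Step 1: turning the boundary into a small measure.}
Give each boundary component a regular real analytic parametrization by $s\in\R/\ell\Z$, such that $|\dd f/\dd s|\leqslant1$ and the numbers $\ell$ add up to at most $2\mathsf L+1$. Along it, attach the flat cylinder $(\R/\ell\Z)\times[0,2]$ with coordinates $(s,t)$. The result is a bordered Riemann surface whose components have genus $0$. By Koebe's theorem we can embed it conformally in $\C$, and we use this embedding from now on.

Extend $f$ to the cylinders by $f(s,t)=f(s,0)$, and put $t=0$ on $\Sigma$. Define two measures on $\C$:
\[
\mu:=\mathbf 1_\Sigma\,f^*\omega,\qquad\beta:=\mathbf 1_{\{0<t<1\}}\,\dd s\,\dd t+\dist(f,K)^2\,\mu .
\]
Then $\mu(\C)=\mathsf A$. Since $T$ is supported in $K$, we have $\beta(\C)=o(\mathsf A)$.

\medskip\noindent
{\bf Step 2: choosing annuli.}
Fix a large $M$ and a small $\epsilon>0$, and put $\delta=M^{-1/2}$. Apply the theorem above with $k=\lfloor\mathsf A/M\rfloor$. Far enough in the sequence, at least $k/2$ of the annuli satisfy
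\begin{equation}\label{good}
\mu(A)\geqslant cM,\qquad\mu(2A)\leqslant3M,\qquad\beta(2A)\leqslant\epsilon .
\end{equation}
Call them {\em good}. For a good annulus, centered at $0$ say, put $x=z/R$ and $y=r/z$, with $y=0$ if $r=0$. The map $\iota=(x,y)$ embeds the interior of $2A$ properly in the bidisc $W=\{|x|<2,\ |y|<2\}$. Its image is $\{xy=r/R\}$, or $\{y=0\}$ if $r=0$, and has bounded area.

By the pigeonhole principle and~\eqref{length-area}, there is $a\in[e^\delta,2e^{-\delta}]$ such that the circle $|x|=a$ is transverse to $\partial\Sigma$ and
\begin{equation}\label{collar}
\mu\{ae^{-\delta}<|x|<ae^{\delta}\}\lesssim\sqrt M,\qquad\Length f(\Sigma\cap\{|x|=a\})\lesssim\sqrt M .
\end{equation}
Choose $b$ in the same way for $y$; for $r=0$ any $b$ in the same interval will do. Let $A':=\{|x|\leqslant a,\ |y|\leqslant b\}$, so that $A\subset A'\subset2A$.

\medskip\noindent
{\bf Step 3: the current of a good annulus.}
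We claim that there is a constant $C_0$, independent of $M$, with the following property. If $\epsilon=\epsilon(M)$ is small enough, then for every good annulus
\begin{equation}\label{block}
\Big\|f_*[\Sigma\cap A']-Z-\sum u_*[B]\Big\|\leqslant C_0\sqrt M,
\end{equation}
where $Z$ is a rational cycle in $K$, and the sum is over at most two $C_0M$-rings $(B,u)$ in $K$.

It suffices to prove this along a subsequence of an arbitrary sequence of good annuli, taken from any planar curves, with $M$ fixed and $\epsilon\to0$. We may assume that $a$, $b$ and $r/R$ converge. We keep the letters $a,b$ for the first two limits, and call the third $q$.

Consider $F=(\iota,f)$, with values in $W\times Y$. On the cylinders $|\dd f|\leqslant1$, so the Dirichlet integral of $f$ on $2A\cap\{0<t<1\}$ is $O(\epsilon)$. That of $\iota$ is bounded, because $\iota$ is holomorphic of bounded area. By Cauchy--Schwarz,
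\[
\int_0^1\Length F(2A\cap\{t=t_0\})\,\dd t_0=\int_{2A\cap\{0<t<1\}}|\partial_sF|\,\dd s\,\dd t\lesssim\sqrt\epsilon .
\]
So we can choose levels $t_0\in(0,1)$ whose lengths tend to $0$. Lemma~\ref{lem-limit} applies to the restrictions of $F$ to the part $\{t\leqslant t_0\}$ of the interior of $2A$. It gives a limit cycle $\Gamma$ in $W\times Y$.

The projection of $\Gamma$ to $W$ is at most the reduced curve $[xy=q]$, since the same is true, with $r/R$ in place of $q$, along the sequence. Therefore $\Gamma$ consists of two kinds of components.
\begin{itemize}
\item Components contained in fibers $\{w\}\times Y$. They are compact, hence rational. They are finite in number, because curves in $Y$ have area bounded below.
\item At most one component over each irreducible component of $\{xy=q\}$. It has degree one over a smooth curve, so it is the graph of a holomorphic map $u$ to $Y$.
\end{itemize}
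As $\beta(2A)\to0$, the function $\dist(\cdot,K)^2$ has integral zero against $\Gamma\wedge\omega$. Hence the rational curves and the nonconstant maps $u$ lie in $K$. We discard the constant ones.

Restrict each $u$ to the part $B$ of its domain where $|x|\leqslant a$ and $|y|\leqslant b$. This is a round annulus if $q>0$, and a disc if $q=0$. The bounds~\eqref{good} and~\eqref{collar} on the area pass to $\Gamma\wedge\omega$, so $(B,u)$ is a $C_0M$-ring for large $C_0$. Let $Z$ be the sum of the rational components over $\{|x|\leqslant a,\ |y|\leqslant b\}$.

Take a continuous function $0\leqslant\chi\leqslant1$ on $W$, equal to $1$ on $\{|x|\leqslant ae^{-\delta/2},\ |y|\leqslant be^{-\delta/2}\}$ and supported in $\{|x|\leqslant ae^{\delta/2},\ |y|\leqslant be^{\delta/2}\}$. Then $f_*((\chi\circ\iota)[\Sigma])$ converges to the projection of $\chi\Gamma$ to $Y$. By~\eqref{collar}, the former differs from $f_*[\Sigma\cap A']$, and the latter from $Z+\sum u_*[B]$, by currents of total variation $\lesssim\sqrt M$. This proves~\eqref{block}.

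\medskip\noindent
{\bf Step 4: conclusion.}
Let $M\to\infty$, and for each $M$ take a member of the sequence so far out that Step 2 applies with $\epsilon=\epsilon(M)$. Let $\Sigma'$ be the union of the sets $\Sigma\cap A'$ over the good annuli. Its area is $\gtrsim\mathsf A$. It is cut out by arcs of total length $\lesssim k\sqrt M=o(\mathsf A)$. By Lemma~\ref{lem-cut}, $(\Sigma',f)$ generates $T$. Adding the inequalities~\eqref{block}, we see that $f_*[\Sigma']$ differs by $o(\mathsf A)$ in norm from the sum of a rational cycle and at most $2k$ rings of size $C_0M$. Since $kM\leqslant\mathsf A$, Proposition~\ref{prop-rings} follows. \qed

\section{\bf Rational curves closing up all rings}\label{sect-close}

Now let $Y=G/P$ be a flag manifold, for instance $\CP^N$. Fix a maximal compact subgroup $G_c\subset G$ and a very ample line bundle $L$ with a $G_c$-invariant metric. Let $\omega$ be its Chern form, so that the area of a closed curve is its degree.

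\begin{proposition}\label{prop-close}
For every $M$-ring $(A,u)$ in $Y$ there is a holomorphic map $\Phi:\CP^1\to Y$ such that
\[
\big\|\Phi_*[\CP^1]-u_*[A]\big\|\lesssim\sqrt M\,\log M .
\]
\end{proposition}

The proof is given in Sect.~\ref{sub-close}.

\subsection{Proofs of Theorem~\ref{thmA} and its corollaries}

We recall a standard smoothing construction. Let $g:\CP^1\to Y$ be nonconstant, and let $Z$ be a rational cycle. Any two points of $Y$ are joined by a chain of rational curves. So there is a rational cycle $Z_0$ such that, for every $k\geqslant1$, the cycle $g_*[\CP^1]+Z_0+kZ$ is the image of a chain of projective lines. The first line is mapped by $g$ and is attached at $\infty$, and the components of $Z$ appear through $k$-fold covers. Since $T_Y$ is globally generated, such a chain can be smoothed~\cite[Theorem~II.7.6]{Kol}. We obtain maps $g_p:\CP^1\to Y$ with
\begin{equation}\label{smoothing}
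g_p\to g\ \text{ locally uniformly on }\C,\qquad(g_p)_*[\CP^1]\to g_*[\CP^1]+Z_0+kZ .
\end{equation}
Taking $k$ large shows that a nonzero normalized rational cycle is a limit of normalized irreducible rational curves.

\begin{proof}[Proof of Theorem~\ref{thmA}]
Let $\mathcal R$ be the closure of the set of currents $[R]/\deg R$, with $R\subset Y$ an irreducible rational curve. By the preceding remark, $\mathcal R$ is convex and contains all normalized rational cycles. The discs $\D_r$, $r\to\infty$, of a parametrization of $R$ generate $[R]/\deg R$ both as an Ahlfors current and as a Nevanlinna current. So every element of $\mathcal R$ is a Nevanlinna current of $Y$, and $\mathcal R\subset\oP(Y)$.

Let $T$ be an extreme point of $\oP(Y)$, and take $S_j$ from Proposition~\ref{prop-rings} with $K=Y$. By Proposition~\ref{prop-close}, $S_j$ differs from a rational cycle by a current of norm
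\[
\lesssim k_j\sqrt{M_j}\,\log M_j=o(\mass(S_j)).
\]
Hence $T\in\mathcal R$. The Krein--Milman theorem gives $\oP(Y)=\mathcal R$.

By Proposition~\ref{prop-sub}, the Ahlfors currents of $X$ are the elements of $\mathcal R$ supported in $X$. By Lemma~\ref{lem-convex}(1), the Nevanlinna currents of $X$ are among them. For $X=Y$ the three sets coincide.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-hyp}]
By compactness, the condition in (1) fails if and only if some element of $\mathcal R$ is supported in $X$. This means that $X$ carries an Ahlfors current, which is equivalent to non-hyperbolicity by~\cite{Du08} and Ahlfors' lemma. For (2), if the genus is at most $1$, then $[C]/\deg C$ is generated by an entire curve covering the normalization of $C$ (minus a point if the genus is $0$). So Theorem~\ref{thmA} applies. The converse is~\cite{Du06}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-slow}]
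We may assume that $\chi$ is nondecreasing. By Theorem~\ref{thmA}, there are rational curves $C_t$, $t\geqslant1$, such that every Ahlfors current is a cluster value of $[C_t]/\deg C_t$. We construct nonconstant maps $g_t:\CP^1\to Y$ of degree $d_t$, and radii $R_t$, starting from any $g_1$ and from $R_0=3$.

Given $g_t$, choose $k$ so large that the normalization of $(g_t)_*[\CP^1]+Z_0+k[C_t]$ is within $1/t$ of $[C_t]/\deg C_t$. Let $d_{t+1}$ be the degree of this cycle. Next choose $R_t>R_{t-1}+1$ so large that:
\begin{itemize}
\item $\chi(R_t)\geqslant d_{t+1}+1$;
\item both length-area ratios of $g_t|_{\overline\D_{R_t}}$ are less than $1/t$;
\item both normalized currents of this disc are within $1/t$ of $(g_t)_*[\CP^1]/d_t$.
\end{itemize}
By~\eqref{smoothing}, there is $g_{t+1}$ of degree $d_{t+1}$ whose normalized current is within $2/t$ of $[C_t]/\deg C_t$, and which is as close to $g_t$ on $\overline\D_{R_t+1}$ as we like.

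If these approximations are close enough, the $g_t$ converge to an entire curve $f$ with two properties. The last two conditions hold for $f|_{\overline\D_{R_t}}$ with $2/t$ in place of $1/t$. Moreover, for $R_t\leqslant r\leqslant R_{t+1}$,
\[
T_f(r)\leqslant T_{g_{t+1}}(r)+1\leqslant d_{t+1}\log r+1\leqslant\chi(r)\log r .
\]
The discs $f|_{\overline\D_{R_t}}$ then generate all cluster values of $[C_t]/\deg C_t$, in both senses.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-close}}\label{sub-close}

Let $d=\dim Y$. The big Bruhat cell is a free orbit of a unipotent group $U\subset G$. It is the set $\{\sigma\neq0\}$ for a $U$-invariant section $\sigma$ of $L$. For $\CP^N$ this is an affine chart with its translations, and the reader may keep that case in mind.

Choose a basis $\xi_1,\dots,\xi_d$ of ${\rm Lie}\,U$ with $[{\rm Lie}\,U,\xi_i]\subset{\rm span}(\xi_{i+1},\dots,\xi_d)$, and let $t_1,\dots,t_d$ be the exponential coordinates on the cell. We use three facts about them.
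\begin{itemize}
\item The action of $\exp(s\xi_i)$ adds $s$ to $t_i$ and does not change $t_1,\dots,t_{i-1}$.
\item For some $m$, each $t_i\sigma^m$ is a holomorphic section of $L^m$.
\item Each section of $L$, divided by $\sigma$, is a polynomial in the $t_i$ of bounded degree.
\end{itemize}

Put $\delta=M^{-1/2}$. By~\eqref{length-area}, we can choose closed round annuli or discs
\[
A\supset B_1\supset\dots\supset B_{d+1}=:B
\]
whose boundary circles lie in the collars of $A$, have $u$-length $\lesssim\sqrt M$, and are separated from one another by annuli of width $\gtrsim\delta$.

\medskip\noindent
{\bf Step 1: general position.}
We claim that, after replacing $u$ by $\gamma u$ for a suitable $\gamma\in G_c$:
\begin{enumerate}
\item[(a)] $\sigma\circ u$ has $\lesssim\sqrt M$ zeros in $A\setminus B$;
\item[(b)] $\sigma\circ u$ has at most $\Area\,u(B)+O(\sqrt M)$ zeros in $B$;
\item[(c)] $|\sigma\circ u|\geqslant M^{-C}$ on all the $\partial B_i$, with $C$ depending only on $Y$ and $L$.
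\end{enumerate}
Choose $\gamma$ at random for the Haar measure. The average of the translates of the divisor of $\sigma$ is an invariant closed current in $c_1(L)$, so it equals $\omega$. Hence the expected number of zeros in $A\setminus B$ is the area of $u$ there, which is at most $2\sqrt M$.

The function $\log|\sigma|$ is quasi-plurisubharmonic, so its gradient is in $L^p$ for $p<2$. By H\"older's inequality, for some small $\kappa>0$,
\[
\int_Y|\sigma|^{-\kappa}\big(1+|\dd\log|\sigma||\big)\,\omega^d<\infty .
\]
By the Poincar\'e--Lelong formula, the number of zeros in $B$ differs from $\Area\,u(B)$ by the integral of $u^*\dd^c\log|\sigma|^2$ over $\partial B$. The expected absolute value of this integral is $\lesssim\Length\,u(\partial B)\lesssim\sqrt M$. Similarly, the maximum of $|\sigma\circ u|^{-\kappa}$ on a boundary circle is at most its value at one point plus its total variation, so its expectation is $\lesssim\sqrt M$. Markov's inequality now gives (a), (b) and (c) simultaneously.

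\medskip\noindent
{\bf Step 2: Runge's theorem with a count of poles.}
Let $\psi$ be meromorphic near $B_i$, with $|\psi|\leqslant M^{C'}$ on $\partial B_i$. We claim that $\psi=\rho+s$, where:
\begin{itemize}
\item $s$ is holomorphic in the interior of $B_i$, and $|s|\leqslant M^{-10}$ on $B_{i+1}$ enlarged by annuli of width $\gtrsim\delta$;
\item $\rho$ is rational, and its poles are those of $\psi$ in $B_i$ together with $O(\sqrt M\log M)$ poles on $\partial B_i$, counted with multiplicity.
\end{itemize}
Indeed, $\psi$ is the sum of its principal parts in $B_i$ and of $\frac1{2\pi i}\int_{\partial B_i}\frac{\psi(w)\,\dd w}{w-z}$. Divide each boundary circle into $O(1/\delta)$ arcs, whose lengths are at most half of their distance to the enlarged $B_{i+1}$. On an arc with midpoint $w_0$, replace $1/(w-z)$ by its Taylor polynomial in $w-w_0$ of degree $p$. The integral becomes a rational function of $z$, with a pole of order at most $p+1$ at each $w_0$. The total error is $\lesssim M^{C'}\delta^{-1}2^{-p}$, whatever the radii of the circles. So some $p=O(\log M)$ suffices.

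\medskip\noindent
{\bf Step 3: making the coordinates rational, one at a time.}
We construct holomorphic maps $e_i$ to $U$, defined near $B_{i+1}$ and at distance $O(M^{-10})$ from the identity, such that $t_1(e_iu),\dots,t_i(e_iu)$ are rational functions $\rho_1,\dots,\rho_i$. Start with $e_0=1$.

Given $e_{i-1}$, put $\psi=t_i(e_{i-1}u)$. Since $\sigma$ is $U$-invariant, $\sigma(e_{i-1}u)$ has the same divisor as $\sigma(u)$, and a comparable norm. So the polar divisor of $\psi$ is at most $m$ times the divisor of $\sigma\circ u$. By (c), $\psi$ is bounded on $\partial B_i$ by a fixed power of $M$. Write $\psi=\rho_i+s_i$ as in Step 2, and set $e_i=\exp(-s_i\xi_i)\,e_{i-1}$. This has the required property. By (a), $\rho_i$ has $\lesssim\sqrt M\log M$ poles outside $B$.

The functions $\rho_1,\dots,\rho_d$ define a holomorphic map $\Phi:\CP^1\to Y$, with $\Phi=e_du$ on $B$. Its degree is the number of zeros of $\sigma\circ\Phi$. In $B$ these are the zeros of $\sigma\circ u$. At a point outside $B$, the order of vanishing is the largest order of a pole of a quotient $(\sigma'/\sigma)\circ\Phi$ with $\sigma'\in H^0(Y,L)$. It is therefore $\lesssim$ the largest order of a pole of the $\rho_i$ at that point. With (b), this gives
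\begin{equation}\label{degree}
\deg\Phi\leqslant\Area\,u(B)+O(\sqrt M\log M).
\end{equation}

\medskip\noindent
{\bf Step 4: comparing the currents.}
The holomorphic map $\eta=\log e_d$ is $O(M^{-10})$ on $B$ enlarged by annuli of width $\gtrsim\delta$. By Cauchy's estimates $\int_{\partial B}|\dd\eta|\lesssim1$, and then $\int_B|\dd\eta|^2\lesssim1$ by Stokes' formula. Applying Stokes' formula to the homotopy $\exp(\lambda\eta)u$, $0\leqslant\lambda\leqslant1$, we get
\[
\big\|\Phi_*[B]-u_*[B]\big\|\lesssim\sup_B|\eta|\cdot\big(\Area\,u(B)+\Length\,u(\partial B)+1\big)\lesssim1 .
\]
In particular $\Area\,\Phi(B)=\Area\,u(B)+O(1)$. By~\eqref{degree}, the area of $\Phi$ outside $B$ is $\lesssim\sqrt M\log M$. The area of $u$ on $A\setminus B$ is at most $2\sqrt M$. Composing $\Phi$ with $\gamma^{-1}$ completes the proof. \qed

\section{\bf Affine lines in complex tori producing all Nevanlinna currents}\label{sect-tori}

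Let $\mathcal L$ be the set of currents in Theorem~\ref{thmB}(3). Consider the probability measures $m$ on $\T\times S^{2n-1}$ which are invariant under the maps $(x,v)\mapsto(x+\lambda v,v)$, $\lambda\in\C$. A measure on $\T$ invariant under $\C v$ is invariant under $K_v$, so it is an average of Haar measures on cosets of $K_v$. By disintegration, $\mathcal L$ is exactly the set of currents
\begin{equation}\label{invariant}
\theta\longmapsto\int\theta_x(v,iv)\,\dd m(x,v).
\end{equation}
Hence $\mathcal L$ is compact and convex, and it is the closed convex hull of the $T_{v,a}$.

We need a version of Ahlfors' islands theorem. Let $\zeta$ be a nonconstant holomorphic function near $\overline\D$. A {\em simple island} of a square grid in $\C$ is a relatively compact domain in $\D$ which $\zeta$ maps biholomorphically onto an open square of the grid.

\begin{lemma}\label{lem-islands}
For every $S>0$, some square grid of mesh $S$ has at least
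\[
S^{-2}\,\Area\,\zeta(\D)-C\,S^{-1}\,\Length\,\zeta(\partial\D)
\]
simple islands, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Translate a grid at random. Almost surely it avoids the critical values and is transverse to $\zeta(\partial\D)$. Let $V$ and $V'$ be the numbers of preimages in $\D$ of its vertices and of the centers of its squares. Let $N$ be the number of points of $\partial\D$ which are mapped to the grid. Both $V$ and $V'$ have expectation $S^{-2}\Area\,\zeta(\D)$, and $N$ has expectation $\lesssim S^{-1}\Length\,\zeta(\partial\D)$.

From each preimage of a vertex, lift the edge going right and the edge going up. At most $N$ of these lifts run into $\partial\D$. We obtain a graph in $\D$ with $V$ vertices and at least $2V-N$ edges. By Euler's formula it has at least $V-N$ bounded faces.

Each bounded face contains a component of the preimage of an open square. This component is relatively compact in $\D$, so it is a proper cover of the square. The degrees of these covers add up to at most $V'$. Hence at least $2(V-N)-V'$ of them have degree one. Taking expectations finishes the proof.
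\end{proof}

\begin{proof}[Proof that (1) and (2) each imply (3)]
By Lemma~\ref{lem-convex} and the Krein--Milman theorem, it suffices to show that an extreme point $T$ of $\oP(\T)$ lies in $\mathcal L$. By Proposition~\ref{prop-sub}, $T$ is generated by discs. We lift them to maps $h:\overline\D\to\C^n$, holomorphic near $\overline\D$, of area $\mathsf A$. Along a subsequence, one coordinate $\zeta=h_1$ has area at least $\mathsf A/n$.

Fix a large $S$. Far enough in the sequence, Lemma~\ref{lem-islands} gives at least $\mathsf A/(2nS^2)$ simple islands. On at least half of them, $h$ has area at most $4nS^2$. On such an island we view $h$ as a holomorphic function of $\zeta$ on a square of side $S$. By Cauchy's estimates, on the concentric square $Q$ of side $S/2$,
\begin{equation}\label{almost-affine}
1\leqslant|h'|\lesssim1,\qquad|h''|\lesssim1/S .
\end{equation}
These squares $Q$ have total $h$-area $\gtrsim\mathsf A$ and total boundary length $\lesssim\mathsf A/S$. Let $S$ tend to infinity slowly along the sequence. By Lemma~\ref{lem-cut}, the union of the squares generates $T$.

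Push forward Lebesgue measure on the squares by $(h,h')$ to $\T\times\C^n$, and divide by their total $h$-area. By~\eqref{almost-affine}, a subsequence converges to a compactly supported measure $\widetilde m$, and
\[
\langle T,\theta\rangle=\int\theta_x(v,iv)\,\dd\widetilde m(x,v).
\]
Let $\phi(x,v)$ be smooth and let $\lambda\in\C$. The derivative of $\phi(h,h')$ in the direction $\lambda$ of the $\zeta$-plane equals $(\dd_x\phi)(\lambda h')+O(1/S)$, and its integral over $Q$ is $O(S)$. Each $Q$ has area $S^2/4$, so in the limit
\[
\int(\dd_x\phi)(\lambda v)\,\dd\widetilde m=0 .
\]
Thus $\widetilde m$ is invariant under $(x,v)\mapsto(x+\lambda v,v)$. The image of $|v|^2\widetilde m$ under $(x,v)\mapsto(x,v/|v|)$ is an invariant probability measure which represents $T$ as in~\eqref{invariant}.
\end{proof}

\begin{proof}[Proof that (3) implies (1) and (2)]
The sets of Ahlfors currents and of Nevanlinna currents are closed. So it suffices to treat a finite convex combination $T=\sum_kc_kT_{v_k,a_k}$. We use the peak functions of~\cite[Sect.~2]{WX}, in the exponential form attributed there to F.~Deng.

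Choose distinct points $z_k\in\partial\D$, and a polynomial map $h_0:\C\to\C^n$ such that $h_0(z_k)$ is a lift of $a_k$. Take $\epsilon>0$ so small that the caps $U_k=\{z\in\overline\D:{\rm Re}(z/z_k)\geqslant1-2\epsilon\}$ are disjoint. For large $\alpha$, put
\[
\psi_k(z)=\exp\big(\alpha(z/z_k-1+\epsilon)\big),\qquad h=h_0+\sum_k\sqrt{c_k}\,\psi_k\,v_k .
\]
Let $w=1$ in the Ahlfors case and $w=\log(1/|z|)$ in the Nevanlinna case, so that the current to be normalized is $h_*(w[\D])$. The Lebesgue integral $I=\int_{U_k}w\,|\psi_k'|^2$ does not depend on $k$, and is at least a constant times $e^{3\alpha\epsilon/2}$. On the other hand $|h'|=O(\alpha e^{\alpha\epsilon})$ on $\overline\D$. So all lengths are $o(I)$ as $\alpha\to\infty$.

Outside $U_k$, both $\psi_k$ and $\psi_k'$ tend to $0$ uniformly on $\overline\D$. Hence the complement of the caps contributes $O(1)$ to the current, and on $U_k$
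\[
h=h_0+\sqrt{c_k}\,\psi_kv_k+o(1),\qquad h'=\sqrt{c_k}\,\psi_k'v_k+O(1).
\]
Moreover the measure $w|\psi_k'|^2/I$ on $U_k$ concentrates at $z_k$. Any limit of $h_*(w[U_k])/I$ on $\T$ is therefore a closed current of the form $\theta\mapsto c_k\int\theta_x(v_k,iv_k)\,\dd m_k(x)$, where $m_k$ is a probability measure on $a_k+K_{v_k}$. Closedness means that $m_k$ is invariant under $\C v_k$, so $m_k$ is the Haar measure of this coset. Thus the discs $h$ satisfy both length-area conditions and generate $T$ in both senses. This completes the proof of Theorem~\ref{thmB}.
\end{proof}

\end{document}
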